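\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,latexsym}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
\newcommand{\calF}{\mathcal F}
\newcommand{\calE}{\mathcal E}
\newcommand{\Sig}{\Sigma}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{The Riemann surfaces which underlie Alexandrov embedded constant mean curvature surfaces in $\R^3$}
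\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first prove that a compact Riemann surface is the conformal compactification of an Alexandrov embedded constant mean curvature surface if and only if it is conformal to a closed, mean convex, Alexandrov embedded surface. The ends can then be placed at any sufficiently dense finite set. In the second part of the paper we show that this is a severe restriction. It forces the limit set of the associated Schottky group to have Hausdorff dimension less than one, and this bound is sharp. We deduce that most Riemann surfaces of large genus underlie no Alexandrov embedded constant mean curvature surface, whatever the number and position of the ends. The same Riemann surfaces bound no compact orientable three-manifold with nonnegative scalar curvature and mean convex boundary.
\end{abstract}

\section{Introduction}

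A connected surface $\Sig$ immersed in $\R^3$ is {\it Alexandrov embedded} if it is the boundary of a connected three-manifold $Y$ which is properly immersed in $\R^3$. Its mean curvature $H$ is the average of the principal curvatures for the normal pointing into $Y$. We call $\Sig$ {\it mean convex} if $H>0$ everywhere. Let $\calM_{g,k}$ be the space of complete Alexandrov embedded surfaces of genus $g$, with $k$ ends and constant mean curvature (CMC) equal to $1$.

By the work of Korevaar, Kusner and Solomon \cite{KKS}, each end of such a surface converges exponentially to a Delaunay unduloid, and $Y$ is the union of a compact piece and $k$ solid tubes. In particular $\Sig$ is conformal to $X-P$, where $X$ is a compact Riemann surface and $P$ consists of $k$ points. This defines the forgetful map $\calF_{g,k}$, from $\calM_{g,k}$ to the moduli space of punctured Riemann surfaces.

\medskip

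The problem of finding the image of this map was raised by Mazzeo, Pacard and Pollack \cite{MPP} and by Kusner \cite{Ku}. Both papers show that $\calF_{0,k}$ is onto. In positive genus there are restrictions when $k$ is small. For instance, a surface with three ends has a plane of symmetry. On the other hand, the expected dimension of $\calM_{g,k}$ is $3k$ \cite{KMP}, that of the target is $6g-6+2k$, and it is shown in \cite{MPP} that the codimension of the image stays bounded as $k\to\infty$. So the basic question is which $X$ appear when there is no limit on the number of ends.

\begin{definition}
A compact Riemann surface $X$ is realizable if $X-P$ is conformal to an Alexandrov embedded CMC surface for some finite set $P$.
\end{definition}

The known constructions do not settle this. The surfaces of Kapouleas \cite{Ka} are close to nodal curves. Those of Mazzeo and Pacard \cite{MP} start from Alexandrov embedded minimal surfaces, for which the same question arises. The classification of Grosse-Brauckmann, Kusner and Sullivan \cite{GKS} concerns genus zero. Counting dimensions suggests that every $X$ is realizable, and so does Garsia's theorem \cite{Ga} that every $X$ embeds conformally in $\R^3$. We shall see that this is far from true.

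\medskip

Our first result removes the differential equation from the problem. A subset of $X$ is $d$-dense if every point is within distance $d$ of it, for some fixed metric.

\begin{theorem}
Let $X$ be a compact Riemann surface of genus $g\geq1$. The following are equivalent:
\begin{itemize}
\item[(i)] $X$ is realizable;
\item[(ii)] $X$ is conformal to a closed, mean convex, Alexandrov embedded surface;
\item[(iii)] there is a $d>0$ such that, for every finite $d$-dense set $P\subset X$, the surface $X-P$ is conformal to an element of $\calM_{g,|P|}$.
\end{itemize}
The set of such $X$ is open in moduli space.
\label{th:1}
\end{theorem}

The second result is a conformal obstruction to (ii). Suppose that $X=\del Y$ has genus $g\geq2$. A {\it meridian system} is a family of $g$ disjoint simple closed curves on $X$, with connected complement, which are null-homotopic in $Y$. By Koebe's retrosection theorem it determines a Schottky group $\Gamma$, with domain of discontinuity $\Omega$ and limit set $\Lambda$, such that $X=\Omega/\Gamma$ and these curves lift to loops in $\Omega$. We write $\delta(\Gamma)$ for the Hausdorff dimension of $\Lambda$.

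\begin{theorem}
Let $Y$ be a compact orientable Riemannian three-manifold with nonnegative scalar curvature, whose boundary is connected, mean convex and of genus $g\geq2$. Then meridian systems exist, and each of them has
\[
\delta(\Gamma)<1.
\]
The same inequality holds for the conformal compactification of every $\Sig\in\calM_{g,k}$. For each $g\geq2$, the supremum of $\delta(\Gamma)$ over $\bigcup_k\calM_{g,k}$ is equal to $1$.
\label{th:2}
\end{theorem}

This resembles the theorems of Schoen and Yau \cite{SY} and Nayatani \cite{Na} on the limit sets of conformally flat manifolds of positive scalar curvature. Here, however, $Y$ need not be conformally flat, and $\Gamma$ is not a holonomy group of $Y$.

A given $X$ has infinitely many Schottky uniformizations, so it is not evident that Theorem~\ref{th:2} excludes anything. In fact it excludes almost everything.

\begin{theorem}
Choose $X$ at random in the moduli space of genus $g$, with respect to the normalized Weil--Petersson volume. With probability tending to $1$ as $g\to\infty$, every Schottky group which uniformizes $X$ has $\delta(\Gamma)>1$. Such an $X$ is not realizable: there is no $k$ and no $P$ for which $X-P$ lies in the image of $\calF_{g,k}$.
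\label{th:3}
\end{theorem}

\begin{corollary}
With probability tending to $1$ as $g\to\infty$, $X$ has no mean convex conformal embedding in $\R^3$. Nor is it conformal to an embedded minimal or CMC surface in $S^3$, for any metric of positive scalar curvature on $S^3$.
\end{corollary}

For the last assertion, take for $Y$ a side of the surface for which $H\geq0$, and make $H>0$ by a small conformal change of metric. We point out that Theorem~\ref{th:3} is incompatible with the main assertion of the preprint \cite{Ho}, according to which every $X$ has a Schottky uniformization with $\delta<1$.

\medskip

The tool common to Theorems~\ref{th:1} and \ref{th:2} is an inequality of Hijazi and Montiel \cite{HM}. It says that the spinor which represents a closed mean convex Alexandrov embedded surface is a first eigenspinor of a Dirac operator, and that the eigenvalue is simple. Simplicity allows us to concentrate the mean curvature at finitely many points, where catenoidal ends appear. The inequality itself, applied to large pieces of a covering space of $Y$, makes the Poincar\'e series of $\Gamma$ converge at exponent one. For Theorem~\ref{th:3} we show that a surface with $\delta\leq1$, whose injectivity radius is large at most points, has an approximate mirror symmetry. Such surfaces fill a volume of at most $g^{g+o(g)}$ in the thick part of moduli space, while the total volume is $g^{2g+o(g)}$.

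\medskip

The paper is arranged as follows. In \S2 we study closed mean convex surfaces and prove that (i) implies (ii). In \S3 we construct minimal surfaces with prescribed conformal type, and in \S4 we give them Delaunay ends, which completes the proof of Theorem~\ref{th:1}. Theorem~\ref{th:2} is proved in \S5 and Theorem~\ref{th:3} in \S6.

\section{The geometry and analysis of mean convex surfaces}

We write $\calT_g$ and $\calT_{g,k}$ for the Teichm\"uller spaces, and $N$ for the inward unit normal. We use the standard fact that if the boundaries of two mean convex regions meet transversally, then the corner of their intersection can be rounded, in an arbitrarily small neighbourhood, keeping $H>0$; cf.\ \cite{Gr}.

\subsection{Deforming the conformal structure}

The first lemma says that the conformal type does not see what happens in small disks.

\begin{lemma}
Let $P\subset X$ be finite. Let $\phi_n$ be orientation preserving embeddings, into compact Riemann surfaces $X_n$, of the complement of disks which shrink to the points of $P$. Suppose that the pulled back conformal structures converge to that of $X$, smoothly on compact subsets of $X-P$. Suppose also that the complement of the image of $\phi_n$ consists of $|P|$ disks, each with one marked point. Then the marked surfaces $X_n$ converge to $(X,P)$ in Teichm\"uller space.
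\label{le:disks}
\end{lemma}

\noindent{\bf Proof:} Fix a closed coordinate disk $D$ about $p\in P$. The curve $\phi_n(\del D)$ bounds a disk containing one marked point. Identify it conformally with the unit disk, with this point at $0$. By reflection and a normal family argument, the maps $\phi_n$ subconverge smoothly on $D-\{p\}$ to a rotation. Using a cutoff function, we replace $\phi_n$ by this rotation on a fixed smaller disk. This gives maps $(X,P)\to X_n$, respecting the marked points, whose dilatations tend to $1$. \hfill$\Box$

\medskip

Let $f:X\to\R^3$ be a conformal immersion of a closed surface of genus $g\geq1$, with second fundamental form $A$ and Hopf differential $Q\not\equiv0$. The metric induced by $f+vN$ is
\begin{equation}
|df|^2-2vA+dv^2+v^2A^2.
\label{eq:metric}
\end{equation}
Let $c(v)\in\calT_g$ be its conformal class. The cotangent space of $\calT_g$ consists of the holomorphic quadratic differentials $q$. By (\ref{eq:metric}), $q$ annihilates the image of $Dc(0)$ if and only if $\re(q\bar Q)\equiv0$. We call $f$ {\it regular} if $Dc(0)$ is surjective. The use of the second variation in the next proof comes from Kuwert and Sch\"atzle \cite{KS}.

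\begin{lemma}
There are arbitrarily $\mathcal C^\infty$ small functions $v$ such that $f+vN$ is regular and $c(v)=c(0)$.
\label{le:reg}
\end{lemma}

\noindent{\bf Proof:} Suppose that $f$ is not regular. The quotient of two solutions $q$ is meromorphic, and real on an open set. So the cokernel of $Dc(0)$ has real dimension one. Choose coordinates $c=(c',c'')$ centered at $c(0)$, with $c''$ scalar and $Dc''(0)=0$. The conformal class depends smoothly on the metric in the uniform norm. Hence, after normalizing $q$,
\[
D^2c''(0)(v,v)=\int_X\re q\,(\nabla v,\nabla v)\,dA+\mathcal O(\|v\|_{L^\infty}^2).
\]
Take $v=n^{-1}\chi\cos(n\ell)$, where $\chi$ is a bump function in a small chart on which $q\neq0$, and $\ell$ is linear. After adding a term of size $\mathcal O(1/n)$ from a fixed finite dimensional space, $v$ lies in the kernel of $Dc(0)$. Since $\re q$ is trace-free, two choices of $\ell$ give opposite signs for large $n$.

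By the implicit function theorem there is a two dimensional family of solutions of $c'(v)=0$, tangent to the span of these two functions. On it, $c''$ has a nondegenerate saddle point at $0$. Any nearby nonzero point of the level set $c''=0$ in this family has the required properties. \hfill$\Box$

\medskip

Mean convexity and Alexandrov embeddedness persist under small perturbations. So Lemma~\ref{le:reg} shows that condition (ii) of Theorem~\ref{th:1} is open.

\subsection{Capping off Delaunay ends}

\begin{proposition}
Let $\Sig\in\calM_{g,k}$, $g\geq1$, have compactification $X$. Then $X$ is conformal to a closed mean convex Alexandrov embedded surface, with the same meridians.
\label{pr:cap}
\end{proposition}

\noindent{\bf Proof:} Define $c(v)\in\calT_g$ as above, for $v$ with compact support in $\Sig$. If $q$ is holomorphic on $X$ and $\re(q\bar Q)=0$, then $q$ is a constant multiple of $Q$, because $Q$ is now holomorphic on $\Sig$. But $|q|$ is integrable, while $|Q|$ is not, since an unduloid is periodic and has no umbilics. Thus $q=0$.

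Hence there is a small closed ball $B$, in a finite dimensional space of such functions, which $c$ maps diffeomorphically onto a neighbourhood of $X$. We may assume that the corresponding surfaces are mean convex. Cut off each solid tube of $Y$ at distance $n$ by a slightly convex cap, and round the corners. This gives closed mean convex Alexandrov embedded surfaces, with conformal classes $c_n(v)$, $v\in B$. By Lemma~\ref{le:disks}, $c_n\to c$ uniformly on $B$. By Brouwer's theorem, $c_n$ takes the value $X$ when $n$ is large. \hfill$\Box$

\subsection{The Dirac operator}

We recall the spinor representation of surfaces; cf.\ \cite{KPP}. Identify $\R^3$ with the imaginary quaternions and $\C$ with $\R+\R\qi$, acting on $\HH$ from the left. A conformal immersion $f$ determines a spin bundle $S$ on $X$, and a nowhere vanishing section $\psi$ of $S\otimes_\C\HH$, such that in any holomorphic coordinate
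\begin{equation}
df=\bar\psi\,\qj\,dz\,\psi,\qquad |df|=|\psi|^2|dz|,\qquad N=\psi^{-1}\qi\,\psi .
\label{eq:W}
\end{equation}
Here $X$ is oriented as the boundary of $Y$. For an arbitrary section $\psi$ one computes $d(\bar\psi\,\qj\,dz\,\psi)=-4\im(\bar\psi\,\qk\,\psi_{\bar z})\,dx\wedge dy$. So this form is closed if
\begin{equation}
\psi_{\bar z}=U\qk\,\psi
\label{eq:D}
\end{equation}
with $U$ real, and the converse holds where $\psi\neq0$. In this case $\Delta f=4U|\psi|^2N$, that is, $U=\frac12H|\psi|^2$.

We shall use the following result of Hijazi and Montiel \cite[\S7]{HM}, written in a holomorphic coordinate.

\begin{proposition}
Let $Y$ be a compact spin three-manifold with nonnegative scalar curvature and mean convex boundary. Write the metric of $\del Y$ as $e^{2\omega}|dz|^2$ and set $U=\frac12He^\omega$. Then every smooth section $u$ of the induced spin bundle $S$ satisfies
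\begin{equation}
\int_{\del Y}U|u|^2\,dx\,dy\leq\int_{\del Y}U^{-1}|u_{\bar z}|^2\,dx\,dy .
\label{eq:HM}
\end{equation}
Equality holds if and only if $u$ is the positive chirality part of the restriction of a parallel spinor on $Y$.
\label{pr:HM}
\end{proposition}

From now until the end of \S4, $f$ is a regular, closed, mean convex Alexandrov embedding, and $X$ carries the induced metric. By (\ref{eq:HM}), $S$ has no holomorphic sections. So $\bar\del$ is invertible on $S$. Its inverse is given by the Szeg\H{o} kernel $\mathcal S$, which is antisymmetric, holomorphic off the diagonal, and satisfies
\[
\mathcal S(z,w)=\frac1{\pi(z-w)}+\mathcal O(z-w).
\]
Set $K=\mathcal S\,\qk$, so that $\overline{K(x,y)}=K(y,x)$. For a positive function $h$ define, using unit frames,
\[
(T_h\phi)(x)=\int_XK(x,y)\,h(y)\,\phi(y)\,dA(y).
\]
This operator is compact on $L^\infty$, commutes with right multiplication by $\HH$, and is symmetric in $L^2(h\,dA)$. Equation (\ref{eq:D}) says that $T_{h_0}\psi=\psi$, where $h_0=H/2$. We call an eigenvalue {\it simple} if its generalized eigenspace is one quaternionic line.

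\begin{lemma}
The eigenvalue $1$ of $T_{h_0}$ is simple.
\label{le:simple}
\end{lemma}

\noindent{\bf Proof:} Let $\phi=u_1+u_2\qj$ solve (\ref{eq:D}). Then $|\phi_{\bar z}|=U|\phi|$, so both $u_1$ and $u_2$ give equality in (\ref{eq:HM}). Parallel spinors form a space of real dimension at most $4$, and $u_1$ determines $u_2$ by (\ref{eq:D}). So the eigenspace is $\psi\HH$. There are no Jordan blocks, by symmetry. \hfill$\Box$

\medskip

For $h$ near $h_0$, the operator $T_h$ therefore has a simple real eigenvalue $\kappa$ near $1$. Let $\psi_h$ be the spectral projection of $\psi$ onto its eigenspace. It solves (\ref{eq:D}) with the potential $\kappa^{-1}h|\psi|^2$. So $\bar\psi_h\,\qj\,dz\,\psi_h$ is closed, and has a class $\Per(h)\in H^1(X;\R^3)$, with $\Per(h_0)=0$.

\begin{lemma}
The differential of $\Per$ at $h_0$ is surjective.
\label{le:per}
\end{lemma}

\noindent{\bf Proof:} Let $\beta$ be a closed $\R^3$-valued one-form. Since $f$ is regular, there is a smooth path $v_t$, with $v_0=0$, such that the metric defined by $d(f+v_tN)+t\beta$ has conformal class $X$. After pulling back by a smooth isotopy, this form can be written $\bar\phi_t\,\qj\,dz\,\phi_t$ with $\phi_0=\psi$. It is closed, so $T_{h_t}\phi_t=\phi_t$ for a smooth path $h_t$. By simplicity $\psi_{h_t}=\phi_ta_t$, with $a_t\in\HH$ and $a_0=1$. Hence $\Per(h_t)=t\,\bar a_t[\beta]a_t$, whose derivative at $0$ is $[\beta]$. \hfill$\Box$

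\medskip

We fix an affine space $\mathcal H$ of smooth functions through $h_0$, of dimension $6g$, on which $\Per$ is a local diffeomorphism at $h_0$.

\section{Minimal surfaces close to a mean convex surface}

By a {\it $k$-noid} we mean a complete Alexandrov embedded minimal surface of finite total curvature with $k$ catenoidal ends, such that the three-manifold lies on the side of the axis at each end. It is {\it nondegenerate} if it has no nonzero Jacobi field which is $\mathcal O(|x|^{-3/2})$ at infinity.

\begin{proposition}
If $d$ is small, then for every finite $d$-dense set $P$, the surface $X-P$ is conformal to a nondegenerate $k$-noid $\Sig_0$, with $k=|P|$. Moreover, $\Sig_0$ belongs to a continuous family of $k$-noids $\Sig_t$, where $t$ ranges over a neighbourhood of $(X,P)$ in $\calT_{g,k}$ and $\Sig_t$ has conformal class $t$.
\label{pr:noid}
\end{proposition}

The proof occupies the next two subsections.

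\subsection{Step 1: existence}

Assume first that $P$ is $d$-separated and $2d$-dense. All limits are taken as $d\to0$, and are uniform in $P$. Let $V_p$ be the Voronoi cell of $p\in P$. Identify the fibres of $S$ over $V_p$ by parallel transport from $p$.

Let $K^P$ be the kernel which equals $K(p,p')$ on $V_p\times V_{p'}$ when $p\neq p'$, and $0$ on $V_p\times V_p$. We have $|K^P-K|\leq Cd\,\dist(x,y)^{-2}$ when $\dist(x,y)\geq10d$. We also have $|K^P|\leq C/d$ and $|K|\leq C/\dist(x,y)$ everywhere. Therefore
\begin{equation}
\sup_x\int_X|K^P(x,y)-K(x,y)|\,dA(y)\leq Cd\,|\log d|.
\label{eq:norm}
\end{equation}
So the operators $T_h^P$ with kernel $K^P$ converge to $T_h$ in norm on $L^\infty$. Both depend linearly on $h$. The range of $T^P_h$ consists of sections which are constant on the cells, and on these it acts by the matrix
\[
(b_p)\longmapsto\Big(\sum_{p'\neq p}K(p,p')\,m_{p'}\,b_{p'}\Big),\qquad m_p=\int_{V_p}h\,dA .
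\]
This matrix is symmetric with respect to the weights $m_p$. Hence, for $h\in\mathcal H$ in a fixed neighbourhood of $h_0$, it has a simple real eigenvalue $\kappa$ near $1$. The spectral projection of $\psi$ is an eigenvector $(b_p)$. It converges to $\psi_h$ in $L^\infty$, together with its derivatives in $h$.

Define the meromorphic section
\[
\psi^P=\kappa^{-1}\sum_pK(\cdot,p)\,m_p\,b_p .
\]
Let $z$ be a holomorphic coordinate centered at $p$ and isometric there, chosen from a compact family of charts. Then
\begin{equation}
\psi^P=(1+a_pz^{-1}\qk)\,b_p+e_p(z),\qquad a_p=\frac{m_p}{\pi\kappa},
\label{eq:local}
\end{equation}
where $e_p$ is holomorphic and $a_p$ is comparable to $d^2$. The eigenvector equation says exactly that $e_p(0)=0$. Points of $V_p$ are at distance at least $d/2$ from $P-\{p\}$. So the estimate which gave (\ref{eq:norm}) also shows that $e_p$ and its derivatives in $h$ tend to $0$ uniformly on $V_p$.

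The first term in (\ref{eq:local}) represents, by (\ref{eq:W}), the catenoid
\begin{equation}
z\longmapsto\bar b_p\left((\bar z+a_p^2/z)\,\qj+2a_p\log|z|\,\qi\right)b_p .
\label{eq:cat}
\end{equation}
Its waist is at $|z|=a_p$. Because $a_p>0$, its end $z\to0$ lies on the side of the waist opposite to $\bar b_p\qi b_p\approx N(p)$. This is where the sign of $H$ enters: the neck points out of $Y$.

The norm of this first term is $(1+a_p^2/|z|^2)^{1/2}|b_p|$. So $\psi^P$ has no zeros, and on $V_p$ the closed form $\bar\psi^P\qj\,dz\,\psi^P$ agrees with the differential of (\ref{eq:cat}) up to a relative error $o(1)$. Since $e_p(0)=0$, the difference of the two forms is bounded near $p$, and there is no period around $p$. We thus obtain a class $\Per^P(h)\in H^1(X;\R^3)$. It can be computed on loops of bounded length which stay at distance $d/3$ from $P$. So $\Per^P\to\Per$ in $\mathcal C^1$ on a neighbourhood of $h_0$ in $\mathcal H$.

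By Lemma~\ref{le:per} we can choose $h\to h_0$ so that
\begin{equation}
\Per^P(h)=0\quad\mbox{and}\quad D\Per^P(h)\ \mbox{is invertible}.
\label{eq:closed}
\end{equation}
We obtain a complete conformal minimal immersion $f^P:X-P\to\R^3$ with catenoidal ends.

\medskip

We check that it is Alexandrov embedded. Fix $R$ large. After translation and dilation by $1/a_p$, the piece $a_p/R\leq|z|\leq Ra_p$ converges smoothly to a piece of a catenoid. The plane of the waist of this catenoid cuts it along a convex curve, which bounds a flat disk $\Delta_p$. Cut the surface along these $k$ curves.

The piece $|z|\leq a_p/R$ is a graph of small slope over the exterior of a disk. So each noncompact component, together with $\Delta_p$, is embedded, and bounds a region $Y_p\subset\R^3$ on the side of the axis.

On the compact component, $f^P\to f$ uniformly, after a translation. Outside the disks $|z|<Ra_p$ we have $|df^P-df|\leq C/R+o(1)$. Enlarge the flat manifold $Y$ by an exterior collar, and lift this component to a tubular neighbourhood of $\del Y$. Away from the necks it is a normal graph over the complement of $k$ disjoint small disks in $\del Y$. Over each of these disks lies half of a neck, which we close with $\Delta_p$. The result is an embedded closed surface isotopic to $\del Y$, and it bounds a compact domain. Attaching the regions $Y_p$ to this domain along the $\Delta_p$ gives the required three-manifold.

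\medskip

Now let $P$ be any finite $d$-dense set. A maximal $d$-separated subset $P'$ is $2d$-dense, and we carry out the construction for $P'$. Then we give each point of $P-P'$ a small weight $m_p=m$. When $m=0$, the enlarged matrix is block triangular, and $\kappa$ is still a simple eigenvalue. At the new points the eigenvector has components $b_p=\psi^{P'}(p)\neq0$. By the implicit function theorem, (\ref{eq:closed}) persists for small $m>0$. At each new point, (\ref{eq:local}) holds with $a_p\to0^+$ as $m\to0$, and with $e_p=\mathcal O(z)$ uniformly. The preceding argument shows that we have attached small outward necks to the surface $f^{P'}$. So the result is again Alexandrov embedded. We call it $\Sig_0$.

Finally, keep the weights as the same functions of $h$, and deform the conformal structure away from $P$. Such deformations fill a neighbourhood in $\calT_{g,k}$, and the Szeg\H{o} kernel depends continuously on them. The implicit function theorem applied to (\ref{eq:closed}) gives the family $\Sig_t$.

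\subsection{Step 2: nondegeneracy}

Here $\psi$ and $N$ refer to $\Sig_0$. The Jacobi equation $\Delta v+|\nabla N|^2v=0$ is conformally invariant, and $N$ is smooth on $X$. So a Jacobi field $v=\mathcal O(|x|^{-3/2})$ extends smoothly to $X$, and is $\mathcal O(|z|^2)$ at each $p$. As in the theory of conjugate Jacobi fields \cite{MR}, consider the closed $\R^3$-valued form
\[
\alpha=*(N\,dv-v\,dN).
\]
It is smooth on $X$, and is $\mathcal O(|z|)$ at each $p$.

We claim that $\alpha$ is exact. Differentiate the multivalued minimal immersion $f^P$ in any direction of $\mathcal H$, and call the result $\dot f$. Near each $p$ it is single valued and $\mathcal O(|z|^{-1})$. The function $u=\langle\dot f,N\rangle$ is a multivalued Jacobi field, so $*(u\,dv-v\,du)$ is closed. The form
\[
*(u\,dv-v\,du)-\langle\dot f,\alpha\rangle=-v*\langle d\dot f,N\rangle
\]
is single valued and bounded, and its differential is $-\langle d\dot f\wedge\alpha\rangle$. By Stokes' theorem, the integral of $\langle d\dot f\wedge\alpha\rangle$ over the complement of small disks about $P$ tends to $0$. Since $\langle\dot f,\alpha\rangle$ is bounded near $P$, this limit is the cup product of $[\alpha]$ with the period class of $\dot f$. By (\ref{eq:closed}) the latter class is arbitrary. So $\alpha=dw$ for some $w:X\to\im\HH$.

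Set $\chi=v+w$. Since $\psi$ is holomorphic on $X-P$, we have $(\psi\chi)_{\bar z}=\frac12\psi(\chi_x+N\chi_y)$. The same identity applied to $\psi N=\qi\psi$ gives $N_x+NN_y=0$. Hence
\[
\chi_x+N\chi_y=v_x-(Nv_y-vN_y)+Nv_y+N(Nv_x-vN_x)=v(N_y-NN_x)=0 .
\]
So $\psi\chi$ is meromorphic. Near $p$ we have $\chi=\chi(p)+\mathcal O(|z|^2)$, and therefore
\[
\psi\chi=(1+a_pz^{-1}\qk)\,b_p\chi(p)+\mathcal O(z).
\]
As $S$ has no holomorphic sections, $\psi\chi=\kappa^{-1}\sum K(\cdot,p)\,m_pb_p\chi(p)$. Comparing constant terms shows that $(b_p\chi(p))$ is an eigenvector with eigenvalue $\kappa$. This eigenvalue is simple, so $\chi$ is constant. Thus $v=0$, and Proposition~\ref{pr:noid} is proved. \hfill$\Box$

\section{Adding Delaunay ends}

Mazzeo and Pacard \cite{MP} attach Delaunay ends to any nondegenerate $k$-noid. We need to do this while keeping the conformal structure exactly fixed. We use their linear analysis, and do the matching in a way which allows for this extra condition.

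\subsection{CMC perturbations of half of an unduloid}

For small $\eta>0$, let $D_\eta$ be the unduloid with neck radius $1$ and mean curvature $\eta$. Let $(s,\theta)\in\R\times S^1$ be its isothermal coordinates, with a neck at $s=0$, and let $r_\eta(s)\geq1$ be the distance to the axis. As $\eta\to0$, $D_\eta$ converges smoothly on compact sets to a catenoid $D_0$. Let $\calE^{j,\alpha}$ be the space of functions on $[s_0,\infty)\times S^1$ with finite norm
\[
\sup_{s\geq s_0}e^{3(s-s_0)/2}\|w\|_{\mathcal C^{j,\alpha}([s,s+1]\times S^1)} .
\]
Let $\Pi$ be the projection onto the Fourier modes $e^{ij\theta}$ with $|j|\geq2$. The following facts are proved in \cite{MP} and are restated, up to a dilation, in \cite[\S\S2.5, 2.6]{MPP}.

\begin{itemize}
\item[(a)] The normal graph of $w$ over $D_\eta$ has mean curvature $\eta$ if and only if $L_\eta w=r_\eta\mathcal Q_\eta(w/r_\eta)$. Here $L_\eta$ is the sum of $\del_s^2+\del_\theta^2$ and a potential with values in $[0,2]$. The operator $\mathcal Q_\eta$ vanishes to second order at $0$, with bounds independent of $s$ and $\eta$.
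\item[(b)] For $F\in\calE^{0,\alpha}$ the problem $L_\eta w=F$, $\Pi w(s_0,\cdot)=0$, has a solution with $\|w\|_{\calE^{2,\alpha}}\leq C\|F\|_{\calE^{0,\alpha}}$. The constant is independent of $s_0$ and of small $\eta$.
\end{itemize}
Both facts pass to the limit $\eta=0$. The solution in (b) is unique. Indeed, homogeneous solutions in the modes $|j|\leq1$ decay no faster than $e^{-s}$, and the other modes satisfy the maximum principle.

Since $r_\eta\geq1$ and the derivatives of $\log r_\eta$ are uniformly bounded, the right side in (a) is uniformly quadratic as a map $\calE^{2,\alpha}\to\calE^{0,\alpha}$. The contraction mapping theorem gives $c_0>0$, independent of $s_0$, with the following property. If $\eta\geq0$ is small, $y=\Pi y$ and $\|y\|_{\mathcal C^{2,\alpha}}\leq c_0$, there is a unique small solution $w(\eta,y)\in\calE^{2,\alpha}$ of the equation in (a) with $\Pi w(s_0,\cdot)=y$. Its graph is an embedded end. By uniqueness and elliptic estimates, $w(\eta,y)$ depends continuously on $(\eta,y)$, including at $\eta=0$, in $\mathcal C^2$ on compact sets and in $\mathcal C^\infty$ on compact subsets of $\{s>s_0\}$. Also, $w(0,y)$ is a smooth function of $y$.

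\subsection{Matching with prescribed conformal structure}

Each end of $\Sig_0$ is a normal graph over a catenoid, with graph function $\mathcal O(e^{-2s})$. Choose $s_0$ so large that these functions have norm much less than $c_0$, and that the annuli $s_0\leq s\leq s_0+1$ are strictly stable graphs over planar domains. Let $M$ be the compact part of $\Sig_0$ bounded by the curves $s=s_0+1$. By strict domain monotonicity of eigenvalues, we may assume that the Jacobi operator of $M$ is invertible for the Dirichlet problem.

The positions and sizes of $k$ catenoids near the given ones are described by a parameter $\beta$ near $0$ in $\R^{6k}$. For each end, $\beta$ specifies a similarity of $\R^3$, with ratio $\lambda_p$ say. Given $H\geq0$ small, we apply this similarity to $D_{\lambda_pH}$, and obtain a model end with mean curvature $H$.

Let $\phi\in\mathcal C^{2,\alpha}(\del M)$ be small, and write $\xi=(\phi,\beta)$. There is a unique small normal graph over $M$ with mean curvature $H$ and boundary values $\phi$. Near $s=s_0$ it is a normal graph over each model end. Let $y_p$ be the trace of its graph function at $s=s_0$. Over this model end take the graph of $w_p=w(\lambda_pH,\Pi y_p)$. Near $\del M$ these $k$ graphs are in turn normal graphs over $\Sig_0$, with trace $\phi'$ on $\del M$. Define
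\[
G_H(\xi)=\Big(\phi-\phi',\ \big((1-\Pi)(y_p-w_p(s_0,\cdot))\big)_{p\in P}\Big)\in\mathcal C^{2,\alpha}(\del M)\times\R^{3k}.
\]
The traces $y_p$ and $\phi'$ are taken in the interior of the respective surfaces. Hence $G_H(\xi)-(\phi,0)$ is a continuous compact map of $(H,\xi)$. Moreover $G_0$ is $\mathcal C^1$, and is Fredholm of index $3k$.

If $G_H(\xi)=0$, then the compact piece and each end have two curves in common. Between these curves they are graphs over the same planar annulus, with the same mean curvature and boundary values. So they coincide there, and together form a complete surface with mean curvature $H$. It is Alexandrov embedded, since its compact part is close to $M$ and its ends bound embedded solid regions on the correct side. Let $c(H,\xi)$ be its conformal class, in a chart of $\calT_{g,k}$ centered at $(X,P)$. By Lemma~\ref{le:disks}, $c$ is continuous on the closed set $\{G_H(\xi)=0\}$. Extend it to a bounded continuous map for all small $(H,\xi)$.

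\begin{lemma}
The differential $DG_0(0)$ is surjective.
\end{lemma}

\noindent{\bf Proof:} An element $(\dot\phi,\dot\beta)$ of the kernel gives Jacobi fields on $M$ and on the ends. They agree on the boundaries of the overlapping annuli, and hence on these annuli, by stability. We get a Jacobi field on $\Sig_0$ which equals $\dot\phi$ on $\del M$. On each end it equals the normal part of the infinitesimal similarity $\dot\beta$, up to $\mathcal O(e^{-3s/2})$. By nondegeneracy, $\dot\beta$ determines this field, so the kernel injects into $\R^{6k}$.

The Wronskian at infinity is a symplectic form on $\R^{6k}$, since on a catenoid the similarities give both solutions in each of the modes $j=0,\pm1$. By Green's formula the kernel is isotropic. So its dimension is at most $3k$, which is the index. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{th:1}:} Clearly (iii) implies (i). Proposition~\ref{pr:cap} shows that (i) implies (ii), and we saw in \S2.1 that (ii) is open. Assume (ii). By Lemma~\ref{le:reg} we may take $f$ regular, so that Proposition~\ref{pr:noid} applies.

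The $k$-noids $\Sig_t$ give a continuous family $\xi_t$, with $\xi_0=0$, $G_0(\xi_t)=0$ and $c(0,\xi_t)=t$. Let $Z$ be a closed complement of the kernel of $DG_0(0)$, and let $L$ be the restriction of $DG_0(0)$ to $Z$. On a product of small balls, consider the map
\[
(t,\zeta)\longmapsto\left(c(H,\xi_t+\zeta),\ L^{-1}G_H(\xi_t+\zeta)\right),\qquad\zeta\in Z .
\]
It is a compact perturbation of the identity. When $H=0$, the second component differs from $\zeta$ by at most $\|\zeta\|/2$. We can deform it linearly to $\zeta$, and then deform the first component to $c(0,\xi_t)=t$, without creating zeros on the boundary. So the Leray--Schauder degree is $1$. By compactness the same is true for small $H>0$.

A zero of this map is an Alexandrov embedded surface with constant mean curvature $H$, conformal to $X-P$. A dilation takes it into $\calM_{g,k}$. \hfill$\Box$

\medskip

Note that this CMC surface has the same meridians as the mean convex surface from which we started.

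\section{The dimension of the limit set}

We use the following facts about a Schottky group of rank at least two \cite{Pa}, \cite{Su}. The limit set has area zero, and $\delta=\delta(\Gamma)>0$. The Poincar\'e series of exponent $s$ converges if and only if $s>\delta$. If $\infty\in\Omega$, there is a finite measure $\mu$ on $\Lambda$, the Patterson--Sullivan measure, with $\gamma^*\mu=|\gamma'|^\delta\mu$ for all $\gamma\in\Gamma$.

\subsection{The upper bound}

Let $Y$ be as in Theorem~\ref{th:2} and $X=\del Y$. By \cite[Theorem 1.1 and \S1.4]{CL}, $Y$ is the connected sum of a handlebody and a closed manifold. So meridian systems exist, and we fix one. By the theorem of Meeks and Yau \cite{MY}, its curves bound disjoint embedded least area disks. These are transverse to $\del Y$, by the boundary maximum principle.

Cut $Y$ along the disks. Glue copies of the result, indexed by $\Gamma$, in the same pattern as the tiles of $\Omega$ cut out by the lifted meridians. This gives a covering space of $Y$ with boundary $\Omega$. Let $Y_n$ be the union of the copies indexed by words of length at most $n$. Its boundary is a sphere, made up of a planar domain $\Omega_n\subset\Omega$ and a number of minimal disks.

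On each of the original disks there is a function, smooth up to the boundary, whose image under the Jacobi operator is $1$. Indeed, no boundary condition is imposed, so the cokernel vanishes by unique continuation. Flow along a vector field which is tangent to $\del Y$ and has this normal component. For small times of either sign, we obtain nearby disks whose mean curvature vector points strictly to either chosen side. We use these to make the disks in $\del Y_n$ mean convex, and then round the corners. We do this equivariantly, so that all the caps are copies of $2g$ fixed models. Now $Y_n$ is a compact orientable, hence spin, manifold to which Proposition~\ref{pr:HM} applies.

Identify each model cap with the Jordan domain it replaces in $\widehat\C$, and transport these identifications by $\Gamma$. We get homeomorphisms $\widehat\C\to\del Y_n$ which are conformal on $\Omega_{n-1}$, and quasiconformal with a bound independent of $n$. Assume that $\infty\in\Omega$. Compose with uniformizations of $\del Y_n$, normalized so that the compositions fix $0$, $1$ and $\infty$. Since $\Lambda$ has area zero, these compositions converge to the identity, smoothly on compact subsets of $\Omega$.

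Let $U_n$ be the function $\frac12He^\omega$ of $\del Y_n$ in the uniformizing coordinate. It follows that $U_n$ converges, locally uniformly on $\Omega\cap\C$, to the corresponding function $U>0$ lifted from $X$. Choose $u\in\mathcal C_0^\infty(\C)$ equal to $1$ on a neighbourhood $O$ of $\Lambda$. Then $u_{\bar z}$ has compact support in $\Omega\cap\C$. By (\ref{eq:HM}) and Fatou's lemma,
\[
\int_{O\cap\Omega}U\,dx\,dy\leq\lim_{n\to\infty}\int U_n^{-1}|u_{\bar z}|^2\,dx\,dy=\int U^{-1}|u_{\bar z}|^2\,dx\,dy<\infty .
\]
Let $B\subset\Omega$ be a small disk whose translates are disjoint. All but finitely many of them lie in $O$. Since $U|dz|$ is invariant, $\int_{\gamma B}U=\int_B|\gamma'|\,U$. So the Poincar\'e series converges at exponent $1$, and $\delta<1$.

The assertion for $\Sig\in\calM_{g,k}$ follows from Proposition~\ref{pr:cap}.

\subsection{Sharpness}

Let $V\subset\R^2$ be a smooth bounded domain with $g$ holes. Let $w$ solve $\Delta w=-1$ in $V$, with $w=0$ on $\del V$. Set $\varrho=x_3^2-\eta^2w$, and consider the handlebody $\{\varrho\leq0\}\subset\overline V\times\R$. On its boundary,
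\[
2H|\nabla\varrho|^3=|\nabla\varrho|^2\Delta\varrho-\nabla^2\varrho(\nabla\varrho,\nabla\varrho)=\eta^4(4w+2|\nabla w|^2)+\mathcal O(\eta^6).
\]
So it is mean convex when $\eta$ is small.

Near $\del V$, use $t=w$ and a coordinate $\theta$ which is constant along gradient lines. The Euclidean metric has the form $a^2dt^2+b^2d\theta^2$, and the metric of each sheet is $(a^2+\eta^2/4t)\,dt^2+b^2d\theta^2$. In this collar replace $t$ by $\int_0^t(1+\eta^2/4t')^{1/2}dt'$, rescaled to have the same range. We obtain maps to the double of $V$ whose dilatations are bounded and tend to $1$ almost everywhere. So the surfaces converge to this double in $\calT_g$ as $\eta\to0$.

The Schottky group of the double is the Fuchsian group which uniformizes $V$. Let the boundary components of $V$ shrink to $g+1$ points of the sphere. The hyperbolic metric of $V$ then converges to one of finite area, so the bottom $\lambda_0$ of its spectrum tends to $0$. Patterson's formula says that $\lambda_0=\delta(1-\delta)$ if $\delta\geq\frac12$, and $\lambda_0=\frac14$ otherwise. Hence $\delta\to1$. Since $\delta$ is continuous on Schottky space, there are mean convex embedded surfaces with $\delta$ arbitrarily close to $1$. Theorem~\ref{th:1} gives CMC surfaces with the same groups. This completes the proof of Theorem~\ref{th:2}. \hfill$\Box$

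\section{Analysis of the forgetful map in large genus}

In this section all surfaces carry their hyperbolic metrics. We fix $\e\in(0,1)$ and consider only surfaces of injectivity radius at least $\e$. The constants $c$ and $C$ depend only on $\e$. Theorem~\ref{th:3} rests on the following statement.

\begin{proposition}
Let $X_n=\Omega_n/\Gamma_n$ have genus $g_n\to\infty$, where $\Gamma_n$ is a Schottky group with $\delta(\Gamma_n)\leq1$. Suppose that, for each $R$, the set of points of injectivity radius less than $R$ has area $o(g_n)$. Then for large $n$ there are open sets $W_n\subset X_n$, and smooth orientation reversing involutions $\iota_n$ of $W_n$, such that:
\begin{itemize}
\item[(i)] the set of points at distance less than $1$ from $X_n-W_n$ has area $o(g_n)$;
\item[(ii)] $\dist(x,\iota_nx)\geq1$ for all $x\in W_n$;
\item[(iii)] the difference between the metric and its pullback by $\iota_n$ tends to $0$ uniformly in $\mathcal C^2$.
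\end{itemize}
\label{pr:inv}
\end{proposition}

This is an averaged relative of the theorems of Bowen \cite{Bo} and of Bishop and Jones \cite{BJ}, by which a connected limit set of dimension one is a circle. We prove it in the next two subsections, usually omitting the index $n$.

\subsection{The limit set as seen from a point}

Let $\rho|dz|$ be the hyperbolic metric of $\Omega$, and $d_\Omega$ its distance function. A unit tangent vector $\xi$ at $x\in\Omega$ determines a covering map $F_\xi:\DD\to\Omega$, with $F_\xi(0)=x$ and derivative along $\xi$. There is a unique M\"obius coordinate on the sphere in which
\[
F_\xi(w)=w^{-1}+\mathcal O(w).
\]
We call it the {\it chart at $\xi$}, or at $x$, since a change of direction only rotates it. In terms of any other coordinate, it has the form
\begin{equation}
z\longmapsto\frac{2e^{i\theta}}{\rho(x)(z-x)}+\mbox{const}.
\label{eq:chart}
\end{equation}
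The map $F_\xi$ is injective on the ball of radius $\e$. So, by Koebe's theorem, in the chart at $x$,
\begin{equation}
\Lambda\cup\{y:d_\Omega(x,y)\geq\e\}\subset\{|y|\leq C\}.
\label{eq:koebe}
\end{equation}
By the Schwarz lemma, $\Lambda$ lies in no disk of radius less than $1$. So for each $z\in\Lambda$ there is $z'\in\Lambda$ with $|z-z'|\geq1$. Applying (\ref{eq:chart}) and (\ref{eq:koebe}) to these two points in the chart at $y$, we find that in the chart at $x$,
\begin{equation}
\rho(y)\,|y-z|\geq c\qquad\mbox{for }z\in\Lambda,\ y\in\Omega,\ |y|\leq C.
\label{eq:perfect}
\end{equation}

The symmetric function
\[
\sigma(x,y)=\tfrac14\rho(x)\rho(y)|x-y|^2
\]
does not depend on the coordinate. In the chart at $x$ it equals $\rho(y)/2$.

Under a change of coordinate, we multiply the Patterson--Sullivan measure by the $\delta$-th power of the modulus of the derivative. Then
\[
\Phi(x)=\int_\Lambda\left(\rho(x)|x-z|^2\right)^{-\delta}d\mu(z)
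\]
is independent of the coordinate and descends to $X$. It is a power of the conformal factor used in \cite{Na}. Let $\mu_\xi$ be the measure in the chart at $\xi$, normalized to have mass $1$. In that chart,
\begin{equation}
\frac{\Phi(y)}{\Phi(x)}=\sigma(x,y)^{-\delta}\int|y-z|^{-2\delta}\,d\mu_\xi(z).
\label{eq:ratio}
\end{equation}

Write $\Var\mu=\int|z|^2d\mu-|\int z\,d\mu|^2$. The quantity $\del\bar\del\log\int|x-z|^{-2\delta}d\mu$ is $\delta^2$ times the variance of $1/(z-x)$, for the probability measure proportional to $|x-z|^{-2\delta}d\mu$. The hyperbolic Laplacian of $\log\rho$ is $1$. So (\ref{eq:chart}) gives $\Delta\log\Phi=\delta^2\Var\mu_\xi-\delta$. Let $\E$ denote the average over the unit tangent bundle of $X$. Integrating over $X$, we obtain
\begin{equation}
\delta\,\E\Var\mu_\xi=1 .
\label{eq:var}
\end{equation}
In particular $\delta\geq c$, by (\ref{eq:koebe}).

\begin{lemma}
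Choose $\xi$ uniformly in the unit tangent bundle of $X_n$. Then, in probability, $F_\xi$ converges locally uniformly to $1/w$, and $\mu_\xi$ converges weakly to the uniform measure on the unit circle.
\label{le:round}
\end{lemma}

\noindent{\bf Proof:} With probability tending to $1$, $F_\xi$ is injective on any given compact subset of $\DD$. By compactness of normalized univalent functions, we may assume that the pair $(F_\xi,\mu_\xi)$ converges in law to a random pair $(F,\mu)$. Here $F$ is univalent on $\DD$, and $\mu$ is a probability measure on the complement of its image. We may also assume that $\delta(\Gamma_n)\to\delta\in(0,1]$. The group $\operatorname{Aut}\DD$ acts on the unit tangent bundle and preserves its volume. So the limit law is invariant under precomposition of $F$ with $\operatorname{Aut}\DD$, followed by renormalization of $F$ and $\mu$. We use $\E$ for the expectation in this law too.

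Set
\[
J(w)=|w^2F'(w)|,\qquad R(w)=\int\left(\frac{(1-|w|^2)|F'(w)|}{|F(w)-z|^2}\right)^\delta d\mu(z).
\]
Then $J(w)$ is the ratio of the invariants $\sigma$ of $\DD$ and of $F(\DD)$, at the pairs $(0,w)$ and $(F(0),F(w))$. Also, $R(w)$ is the quotient (\ref{eq:ratio}) for the latter pair. Hence the automorphism which exchanges $0$ and $w$ preserves $J(w)$ and replaces $R(w)$ by its inverse. Using $R+R^{-1}\geq2$, and then $t^\delta\leq1+t$, we get
\[
\E J(w)^\delta\leq\E\left[J(w)^\delta R(w)\right]\leq1+(1-|w|^2)\,\E\int\frac{|F'(w)|^2}{|F(w)-z|^2}\,d\mu(z).
\]

For $z$ in the support of $\mu$, the function $1/(F-z)$ is a normalized univalent function. On $\frac12<|w|<r$ its modulus lies between $\frac18$ and $(1-r)^{-2}$. The integral of $|F'|^2/|F-z|^2$ over this annulus is the logarithmic area of its image, and so is at most $2\pi\log(8/(1-r)^2)$.

By rotation invariance $\E J(w)^\delta$ is a function $m(|w|)$. Dividing by $1-|w|^2$ and integrating, we find
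\[
\int_{1/2}^r\frac{m(t)}{1-t}\,dt\leq C\log\frac1{1-r}.
\]
Since $J^\delta$ is subharmonic, $m$ is nondecreasing. Therefore $m$ is bounded.

It follows that, almost surely, the zero-free function $w^2F'$ lies in the Hardy space $H^\delta$. Its logarithm then has finite nontangential limits almost everywhere. By Cauchy's estimates, the Schwarzian derivative $S_F$ satisfies $(1-|w|^2)^2|S_F(w)|\to0$ along almost every radius. But the law of this quantity does not depend on $w$. So $S_F\equiv0$, that is, $F=1/w$.

Now $\mu$ is supported in the closed unit disk, so $\Var\mu\leq1$. Equation (\ref{eq:var}) passes to the limit, by (\ref{eq:koebe}). It forces $\delta=1$ and $\Var\mu=1$ almost surely. Thus $\mu$ lives on the unit circle and has mean zero. This says that $R$ is a Poisson integral with $\nabla R(0)=0$. By invariance, $\nabla R$ vanishes on a countable dense set. So $R$ is constant, and $\mu$ is uniform. \hfill$\Box$

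\subsection{An approximate reflection}

Lemma~\ref{le:round} describes $\Omega$ on one side of a circle. We now show that it looks the same on the other side. Call a sequence $x_n\in\Omega_n$ {\it round} if, in the charts at $x_n$, the sets $\Lambda_n$ converge to the unit circle in the Hausdorff sense, and $\rho$ converges to the hyperbolic metric of the two complementary disks, smoothly on compact subsets.

\begin{lemma}
There are sets $G_n\subset X_n$, whose complements have area $o(g_n)$, such that every sequence of points lying over the $G_n$ is round.
\label{le:two}
\end{lemma}

\noindent{\bf Proof:} By Lemma~\ref{le:round}, there are sets $A_n$, with complements of area $o(g_n)$, on which the convergence in that lemma is uniform. On the set $\{(x,y):d_\Omega(x,y)\geq\e\}/\Gamma$, consider the symmetric measure
\[
d\nu=\frac{dA(x)\,dA(y)}{4\sigma(x,y)^2\operatorname{Area}(X)} .
\]
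For fixed $x$, the measure $dA(y)/4\sigma^2$ is Lebesgue measure in the chart at $x$. By (\ref{eq:koebe}) and symmetry, $\nu\{y\notin A_n\}\to0$. By symmetry, and then by (\ref{eq:ratio}) and (\ref{eq:perfect}),
\[
\int\sigma^{\delta/2}d\nu\leq\int\sigma^{\delta/2}\,\frac{\Phi(y)}{\Phi(x)}\,d\nu\leq C\sup_{|z|\leq C}\int_{|y|\leq C}|y-z|^{-3\delta/2}\,d^2y\leq C .
\]
If $x\in A_n$ and $n$ is large, almost every point of the disk $|y|<\frac12$ lies in $\Omega$ and has $d_\Omega(x,y)\geq\e$. Let $A_n(L)$ be the set of $x\in A_n$ for which this disk contains a point $y$, lying over $A_n$, with $\sigma(x,y)\leq L$. The two estimates show that the proportion of $X_n$ outside $A_n(L)$ is at most $CL^{-\delta/2}+o(1)$.

Fix $L$, and let $x_n$ lie over $A_n(L)$, with such a point $y_n$. The transition from the chart at $x_n$ to that at $y_n$ is
\[
m_n(z)=\frac{e^{i\theta_n}}{\sigma(x_n,y_n)(z-y_n)}+a_n .
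\]
Here $c\leq\sigma\leq L$ by (\ref{eq:perfect}), and $|a_n|\leq C$ by (\ref{eq:koebe}). So $m_n$ subconverges to a M\"obius map $m$ with its pole in $|y|\leq\frac12$. Since $\Lambda_n$ is bounded in both charts, $|m_n'|$ is bounded above and below on $\Lambda_n$. Hence $m$ carries the support of one limit measure to that of the other. That is, $m$ preserves the unit circle, and it exchanges the two sides.

The covering maps based at $x_n$ and $y_n$ therefore converge to conformal maps onto the two sides. This gives the convergence of $\rho$, and shows that $\Lambda_n$ accumulates only on the circle. It approaches every point of the circle, because the measures converge. So $(x_n)$ is round. Finally take $G_n=A_n(L_n)$, with $L_n\to\infty$ sufficiently slowly. \hfill$\Box$

\medskip

\noindent{\bf Proof of Proposition~\ref{pr:inv}:} Give $\Omega\times\Omega$ the product metric, and fix a small $c_1>0$. Let $\mathcal R$ be the set of pairs at which $|\sigma-1|<c_1$ and $|\nabla\sigma|<c_1$, the Hessian of $\sigma$ has two eigenvalues less than $\frac14$ and two greater than $\frac34$, and $\nabla\sigma$ is orthogonal to the eigenvectors of the two large eigenvalues. This set is symmetric and $\Gamma$-invariant.

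Consider first the complement of a circle, with reflection $x\mapsto x^*$. If $x$ and $y$ are on the same side, then $\sigma=\sinh^2(d(x,y)/2)$, which has no critical points near the level $1$. On opposite sides, $\sigma=\cosh^2(d(x^*,y)/2)$. Along the graph of the reflection this has Hessian eigenvalues $0,0,1,1$. So if $c_1$ is small, $\mathcal R$ is exactly this graph. For fixed $x$ it is cut out transversally by the two orthogonality equations in $y$.

Now consider a round sequence. By (\ref{eq:perfect}), $\sigma(x_n,\cdot)$ is large near the circle, and elsewhere it converges smoothly to the model. By the implicit function theorem, for large $n$ each $x$ within a bounded distance of $x_n$ has exactly one partner $\iota x$ with $(x,\iota x)\in\mathcal R$. Moreover $\iota$ converges smoothly to the reflection. Sequences at bounded distance from a round sequence are round, and so are their partners. Since $\mathcal R$ is symmetric, $\iota^2=1$.

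We may assume that the injectivity radius tends to infinity uniformly on $G_n$. Let $W_n'$ be the open $1$-neighbourhood of $G_n$, and set $W_n=W_n'\cup\iota W_n'$. Then (i) and (iii) hold. It suffices to check (ii) on $W_n'$. If it fails, then $d_\Omega(\gamma x,\iota x)<1$ for some $\gamma\in\Gamma$. Here $\gamma\neq1$, since $d_\Omega(x,\iota x)\to\infty$. Applying $\iota$ and $\gamma$ gives $d_\Omega(\gamma\iota x,x)<2$ and $d_\Omega(\gamma^2x,\gamma\iota x)<1$. So $\gamma^2\neq1$ moves $x$ by less than $3$. This contradicts the bound on the injectivity radius. \hfill$\Box$

\subsection{Counting surfaces with an approximate reflection}

We now estimate volumes by counting cell decompositions, as is done in \cite{GPY} and \cite{FKM}.

\begin{lemma}
There are at most $C^\ell\ell^b$ combinatorial types of closed connected polygonal surfaces, orientable or not, with at most $\ell$ edges and first Betti number $b$ modulo $2$.
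\label{le:maps}
\end{lemma}

\noindent{\bf Proof:} The edges can be divided into a spanning tree, a spanning tree of the dual graph, and $b$ others. Gluing the faces along the dual tree gives a polygon dissected by disjoint chords. There are at most $C^\ell$ of these. There are at most $(2\ell)^{2b}/b!\leq e^\ell(4\ell)^b$ ways to glue $b$ more pairs of sides. What remains has one boundary circle, and it is closed up by a noncrossing pairing of its sides, in at most $4^\ell$ ways. \hfill$\Box$

\begin{lemma}
A ball of radius $R$ in the Teichm\"uller metric of $\calT_g$ has Weil--Petersson volume at most $C(R)^g$.
\label{le:ball}
\end{lemma}

\noindent{\bf Proof:} The Teichm\"uller and Weil--Petersson norms are the quotients of the $L^\infty$ and $L^2$ norms on Beltrami differentials. So $\|\cdot\|_{WP}\leq C\sqrt g\,\|\cdot\|_T$. In each tangent space, the unit Teichm\"uller ball thus lies in a Euclidean ball of radius $C\sqrt g$ and dimension $6g-6$, whose volume is at most $C^g$.

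The Bers embedding, based at any point, identifies $\calT_g$ with a domain lying between two concentric balls, of universal radii, in a normed space. The Teichm\"uller metric is the Kobayashi metric, by Royden's theorem. So on a ball of some universal radius $r_0$, it is uniformly equivalent to the norm. Such a ball therefore has volume at most $C^g$, and is covered by $C^g$ balls of radius $r_0/2$. The metric is geodesic, so by induction a ball of radius $R$ is covered by $C(R)^g$ balls of radius $r_0$. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{th:3}:} We use three facts about the Weil--Petersson measure. The total volume of moduli space is $g^{2g+o(g)}$ \cite{MZ}. For small $\e$ and large $g$, the probability that the injectivity radius is less than $\e$ is at most a universal constant times $\e^2$ \cite[Theorem 4.2]{Mi}. With probability tending to $1$, the points of injectivity radius less than $\frac16\log g$ have area $\mathcal O(g^{2/3})$ \cite[Corollary 3]{Mo}.

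Let $\mathcal B_g$ be the set of surfaces which have this last property, injectivity radius at least $\e$, and some Schottky uniformization with $\delta\leq1$. It suffices to show that, for each $\e$, the volume of $\mathcal B_g$ is at most $g^{g+o(g)}$. Proposition~\ref{pr:inv} applies to every sequence taken from these sets, so its conclusions hold uniformly on $\mathcal B_g$.

\medskip

We first give each $X\in\mathcal B_g$ an almost symmetric cell decomposition. Let $W(t)$ be the set of $x\in W$ such that both $x$ and $\iota x$ have distance at least $t$ from $X-W$. The complement of $W(1)$ has area $o(g)$. Let $r=\e/100$, and choose a maximal $\iota$-invariant $r$-separated subset of $W(1/4)$. By (ii) and (iii) it is $2r$-dense in $W(1/4)$. Add points, each at distance more than $2r$ from the previous ones, until the set is $2r$-dense in $X$. Around each added point draw the circle of radius $3r$. For each pair $\{p,\iota p\}$, draw this circle around one of the two points, and its image under $\iota$ around the other.

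These curves are $\mathcal C^2$ close to circles of equal radii with $r$-separated centers. So any two of them meet at most twice, and none encloses another. The disks they bound cover $X$. Hence their union is a connected graph whose faces are disks. This decomposition has at most $Cg$ edges, its cells have diameter less than $7r$, and each unit ball in the universal cover meets at most $C$ cells.

If two surfaces have isomorphic oriented decompositions, the isomorphism lifts to a quasi-isometry of the hyperbolic plane with uniform constants. Its boundary map is uniformly quasisymmetric. The Douady--Earle extension \cite{DE} then shows that the two surfaces are at Teichm\"uller distance at most $C$. By Lemma~\ref{le:ball}, it remains to prove that there are at most $g^{g+o(g)}$ combinatorial types.

\medskip

The faces which meet $W(1/2)$ are permuted freely by $\iota$. Only $o(g)$ faces are left over, because the $10r$-neighbourhood of $X-W(1/2)$ misses $W(1)$. Glue the faces of the first kind along the edges they share in $X$, making no other identifications. This gives a surface $\widehat Z$ with $o(g)$ boundary edges, and hence $o(g)$ components. Its interior embeds in $X$, so its total genus is at most $g$. The involution is free and reverses orientation, so $\widehat Z$ is the orientation cover of $Z=\widehat Z/\iota$.

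Close each boundary circle of $Z$ with a polygon. If a component then has Betti number $b$ modulo $2$, its orientation cover has total genus $b$ or $b-1$. So the sum of these Betti numbers is at most $g+o(g)$. There are at most $C^g$ ways to distribute the edges and Betti numbers among the components, and to specify the added polygons. By Lemma~\ref{le:maps}, there are at most $g^{g+o(g)}$ possibilities for $Z$, and hence for $\widehat Z$.

Finally, $X$ is obtained from $\widehat Z$ and $o(g)$ further faces, each with at most $C$ sides, by pairing $o(g)$ sides. This can be done in $g^{o(g)}$ ways. The first assertion of the theorem follows. The second follows from Theorem~\ref{th:2}. \hfill$\Box$

\subsection{The set of realizable surfaces}

We now know that the realizable Riemann surfaces form a nonempty open set in each genus, and that this set has small relative volume when the genus is large. Several questions remain open.

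\begin{itemize}
\item What is the smallest genus in which some Riemann surface is not realizable? The proof of Theorem~\ref{th:3} uses compactness, and gives neither a bound nor an explicit example.

\item Can condition (ii) of Theorem~\ref{th:1} be expressed in terms of $\Gamma$ alone? We do not expect $\delta<1$ to be sufficient. Is there a $\delta_0>0$, independent of the genus, such that $\delta<\delta_0$ is sufficient?

\item How many ends are needed to realize a given $X$, and how does this number behave as $X$ approaches the boundary of the realizable set?

\item Which realizable surfaces underlie embedded CMC surfaces? The Delaunay ends attached in \S4 will in general intersect each other.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{BJ} C. Bishop and P. Jones, {\em Wiggly sets and limit sets}, Ark. Mat. {\bf 35} (1997), 201--224.

\bibitem{Bo} R. Bowen, {\em Hausdorff dimension of quasicircles}, Publ. Math. IH\'ES {\bf 50} (1979), 11--25.

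\bibitem{CL} A. Carlotto and C. Li, {\em Constrained deformations of positive scalar curvature metrics}, J. Differential Geom. (2024), arXiv:1903.11772.

\bibitem{DE} A. Douady and C. Earle, {\em Conformally natural extension of homeomorphisms of the circle}, Acta Math. {\bf 157} (1986), 23--48.

\bibitem{FKM} A. Fletcher, J. Kahn and V. Markovic, {\em The moduli space of Riemann surfaces of large genus}, Geom. Funct. Anal. {\bf 23} (2013), 867--887.

\bibitem{Ga} A. Garsia, {\em An imbedding of closed Riemann surfaces in Euclidean space}, Comment. Math. Helv. {\bf 35} (1961), 93--110.

\bibitem{Gr} M. Gromov, {\em Sign and geometric meaning of curvature}, Rend. Sem. Mat. Fis. Milano {\bf 61} (1991), 9--123.

\bibitem{GKS} K. Grosse-Brauckmann, R. Kusner and J. Sullivan, {\em Coplanar constant mean curvature surfaces}, Comm. Anal. Geom. {\bf 15} (2007), 985--1023.

\bibitem{GPY} L. Guth, H. Parlier and R. Young, {\em Pants decompositions of random surfaces}, Geom. Funct. Anal. {\bf 21} (2011), 1069--1090.

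\bibitem{HM} O. Hijazi and S. Montiel, {\em A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type}, Asian J. Math. {\bf 18} (2014), 489--506, arXiv:1502.04859.

\bibitem{Ho} Y. Hou, {\em On smooth moduli space of Riemann surfaces}, preprint, arXiv:1610.03132.

\bibitem{KPP} G. Kamberov, F. Pedit and U. Pinkall, {\em Bonnet pairs and isothermic surfaces}, Duke Math. J. {\bf 92} (1998), 637--644.

\bibitem{Ka} N. Kapouleas, {\em Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. {\bf 131} (1990), 239--330.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, {\em The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. {\bf 30} (1989), 465--503.

\bibitem{Ku} R. Kusner, {\em Conformal structures and necksizes of embedded constant mean curvature surfaces}, in Global Theory of Minimal Surfaces, Clay Math. Proc. {\bf 2} (2005), arXiv:math/0207160.

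\bibitem{KMP} R. Kusner, R. Mazzeo and D. Pollack, {\em The moduli space of complete embedded constant mean curvature surfaces}, Geom. Funct. Anal. {\bf 6} (1996), 120--137.

\bibitem{KS} E. Kuwert and R. Sch\"atzle, {\em Minimizers of the Willmore functional under fixed conformal class}, J. Differential Geom. {\bf 93} (2013), 471--530.

\bibitem{MP} R. Mazzeo and F. Pacard, {\em Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. {\bf 9} (2001), 169--237.

\bibitem{MPP} R. Mazzeo, F. Pacard and D. Pollack, {\em The conformal theory of Alexandrov embedded constant mean curvature surfaces in $\R^3$}, in Global Theory of Minimal Surfaces, Clay Math. Proc. {\bf 2} (2005), arXiv:math/0110099.

\bibitem{MY} W. Meeks III and S.-T. Yau, {\em The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. {\bf 179} (1982), 151--168.

\bibitem{Mi} M. Mirzakhani, {\em Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. {\bf 94} (2013), 267--300.

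\bibitem{MZ} M. Mirzakhani and P. Zograf, {\em Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. {\bf 25} (2015), 1258--1289.

\bibitem{Mo} L. Monk, {\em Benjamini--Schramm convergence and spectra of random hyperbolic surfaces of high genus}, Anal. PDE {\bf 15} (2022), 727--752, arXiv:2002.00869.

\bibitem{MR} S. Montiel and A. Ros, {\em Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. {\bf 1481}, Springer (1991), 147--174.

\bibitem{Na} S. Nayatani, {\em Patterson--Sullivan measure and conformally flat metrics}, Math. Z. {\bf 225} (1997), 115--131.

\bibitem{Pa} S. Patterson, {\em The limit set of a Fuchsian group}, Acta Math. {\bf 136} (1976), 241--273.

\bibitem{SY} R. Schoen and S.-T. Yau, {\em Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. {\bf 92} (1988), 47--71.

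\bibitem{Su} D. Sullivan, {\em The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES {\bf 50} (1979), 171--202.

\end{thebibliography}
\end{document}
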